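\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SK}{SK}
\newcommand{\no}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\par\smallskip\noindent\textit{Proof.} }

\begin{document}

\title[Infinitely many $R$-equivalence classes]
{Infinitely many $R$-equivalence classes on reductive groups over complex, real and $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

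\begin{abstract}
Over every function field in at least three variables over $\Qb$, $\C$, $\R$ or $\Q_p$, we construct a semisimple group with infinitely many $R$-equivalence classes. In at least four variables, we construct a simply connected one, by finding a biquaternion algebra with infinite reduced Whitehead group $\SK_1$. Over $\Qb$ and $\C$, three variables is the least possible number.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over a field $K$ of characteristic $0$, and let $\cO$ be the semilocal ring of the affine line over $K$ at $0$ and $1$. An element of $G(K)$ is \textit{$R$-trivial} if it equals $h(1)$ for some $h\in G(\cO)$ with $h(0)=1$. Such elements form a normal subgroup. The quotient is the group $G(K)/R$ of $R$-equivalence classes. For $G=\SL_1(D)$, where $D$ is a central division algebra, it is the reduced Whitehead group
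\[
\SK_1(D)=\{y\in D^\times \mid \Nrd y=1\}/[D^\times,D^\times].
\]

The abelianization maps $\mathrm{ab}^i\colon H^i(K,G)\to H^i_{\mathrm{ab}}(K,G)$ of [Bo1], [Bo2] serve to reduce the arithmetic of $G$ to that of tori. For a torus $T$, the group $T(K)/R$ is finite whenever $K$ is finitely generated over $\Q$ or over an algebraically closed field ([CTS], [CTGP]). For general $G$, the group $G(K)/R$ is finite over number fields [Gi1] and over function fields of complex surfaces ([CTGP], together with [dJHS] for type $E_8$). Over the latter fields it depends only on the algebraic fundamental group of $G$ ([BK], [CT1]).

It is an old question whether finiteness persists in higher dimension. Thang ([Th], 6.1, Problems 1 and 2) raised it for simply connected groups over finitely generated fields, and over purely transcendental extensions of $\Q$, $\Q_p$, $\R$ and $\C$. See also [CT2], \S7. We show that over $\Q_p$, $\R$ and $\C$ the answer is negative.

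\no{Theorem} (Theorem 4.4) \textit{Let $k$ be an algebraically closed field of characteristic $0$, the field $\R$, or a $p$-adic field. Let $K$ be any finitely generated extension of $k$, of transcendence degree $d$.}
\begin{enumerate}
\item[(i)] \textit{If $d\ge3$, there is a connected semisimple $K$-group $G$ such that $G(K)/R$ is infinite.}
\item[(ii)] \textit{If $d\ge4$, there is a biquaternion division algebra $D$ over a finite extension $K'$ of $K$ such that $\SK_1(D)$ is infinite. Hence $G(K)/R$ is infinite for the simply connected group $G=R_{K'/K}\SL_1(D)$.}
\end{enumerate}

For algebraically closed $k$, the bound in (i) is sharp by the results just quoted. The bound in (ii) is sharp for biquaternion algebras, because Rost embedded their $\SK_1$ into $H^4(K',\Z/2)$; see [Me]. The examples are explicit (4.5).

In Section 1 we attach a reductive group to a quaternion algebra $Q$ and a quadratic extension $L/K$ with automorphism $\sigma$. Its rational points correspond to elements $\lambda\in L^\times$ such that $\lambda/\sigma\lambda$ is a reduced norm. We give a valuative criterion for such a point not to be $R$-trivial.

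In Section 2 we take for $L$ the function field of $Z\times E$, where $Z$ is a surface and $E$ is an elliptic curve, and for $\sigma$ a translation of order $2$. We construct $Q$ over $Z$ from a family of curves $C_s$ of genus one. By Weil reciprocity, every covering $E\to C_s$ of odd degree that sends the origin to a branch point gives an element $\lambda$ as above.

In Section 3 we use Tate curves to find, for any number field $k'$, such a covering whose branch point is moved in a prescribed way by an element of $\Gal(\Qb/k')$.

In Section 4 we show, using a valuation above a second prime, that this element moves the corresponding $R$-equivalence class. A finite set of classes would be fixed pointwise for large $k'$, so there are infinitely many.

\medskip
\noindent\textit{Remarks} \quad (1) Detecting $\SK_1$ by valuations is Platonov's method [Pl1], and Lemma 1.4 is a form of his computation. Platonov also found algebras with infinite $\SK_1$ [Pl2], over fields that are not function fields of the above kind. The use of a totally degenerate valuation to detect symbols on complex varieties goes back to Gabber [Ga].

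(2) The idea of combining isogenies with the Galois action comes from Nori's work on Griffiths groups [No]. It underlies the examples of infinite Chow groups modulo a prime due to Schoen [Sch], Totaro [To], Diaz [Di] and Scavia [Sca], which suggested our strategy. We use neither those results nor algebraic cycles.

(3) We do not settle the case of fields finitely generated over $\Q$ ([CT2], Probl\`eme 7.6). For them we obtain only that the order of $\SK_1$ can be unbounded under finite extensions of the field of constants (4.5). We also leave open the case of simply connected groups with $d=3$.

\section*{1 \quad Quaternion algebras and $R$-equivalence}

\no{1.1} \textit{Known facts.} \quad All fields other than residue fields and the fields in 3.2 have characteristic $0$. We use the following facts.
\begin{enumerate}
\item[(a)] For a finite extension $K'/K$ and a $K'$-group $G$, we have $(R_{K'/K}G)(K)/R=G(K')/R$. This is immediate from the definition.
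\item[(b)] For a central division algebra $D$, the $R$-trivial points of $\SL_1(D)$ are exactly the elements of $[D^\times,D^\times]$ (Platonov and Voskresenski\u{\i}; see [Vo], \S18).
\item[(c)] For a quaternion algebra $Q$ over a field $L$, the group $\Nrd(Q^\times)$ contains the nonzero squares and the nonzero norms from every finite extension that splits $Q$ ([GS], \S2.6).
\end{enumerate}

\no{1.2} \textit{The group $G_{Q,z}$.} \quad Let $Q$ be a quaternion algebra over a field $K$, and let $z\in K$ be a non-square. Put $L=K(\theta)$ with $\theta^2=z$, and let $\sigma$ generate $\Gal(L/K)$. We define
\[
G_{Q,z}=\{g\in R_{L/K}\GL_1(Q_L)\mid N_{L/K}(\Nrd g)=1\}.
\]
This is a connected reductive group of dimension $7$. It is an extension of the norm one torus $T=R^1_{L/K}\Gm$ by the simply connected group $R_{L/K}\SL_1(Q_L)$. Thus $H^0_{\mathrm{ab}}(K,G_{Q,z})=T(K)$, and $\mathrm{ab}^0$ is the reduced norm.

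Let $t$ be either an element of $K^\times$ or an indeterminate. Consider the algebra $D=Q\otimes(z,t)$ over $K(t)$, and assume that it is a division algebra. The centralizer of $\theta$ in $D$ is $Q\otimes L(t)$, and on it the reduced norm of $D$ equals $N_{L/K}\circ\Nrd$. So $G_{Q,z}$ becomes a subgroup of $\SL_1(D)$ over $K(t)$. By 1.1(b) we obtain a homomorphism
\begin{equation}\tag{1.2.1}
G_{Q,z}(K)/R\longrightarrow \SK_1(D).
\end{equation}

\no{1.3 Lemma.} \textit{If $G_{Q,z}(K)/R$ is infinite, then there is a connected semisimple $K$-group $G'$ such that $G'(K)/R$ is infinite.}

\pf Set
\[
H=\{(g,m)\in R_{L/K}\GL_1(Q_L)\times R_{L/K}\GL_2 \mid \Nrd g=\det m\cdot\sigma(\det m)\}.
\]
The formula $(g,m)\mapsto g\cdot\sigma(\det m)^{-1}$ defines a homomorphism $H\to G_{Q,z}$. It is surjective on $K$-points. Indeed, for $g\in G_{Q,z}(K)$ we can write $\Nrd g=\lambda/\sigma\lambda$ by Hilbert's Theorem 90, and then $g$ is the image of $(g\cdot\sigma\lambda,\ \mathrm{diag}(\lambda,1))$. Hence $H(K)/R$ is infinite.

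Embed $S=R_{L/K}\Gm$ into the center of $H$ by $c\mapsto(c\cdot\sigma c,\,c)$, and put $G'=H/S$. Over an algebraic closure, $H$ consists of the quadruples $(g_1,g_2,m_1,m_2)\in\GL_2^4$ with $\det g_1=\det g_2=\det m_1\det m_2$. This group is the product of $S$ and $\SL_2^4$, so $G'$ is connected and semisimple.

We have $H^1(\cO,S)=\mathrm{Pic}(\cO\otimes_KL)=0$, so $H(\cO)\to G'(\cO)$ is surjective. All points of $S(K)$ are $R$-trivial, since $S$ is open in an affine space. It follows that $H(K)/R\to G'(K)/R$ is injective. \qed

\no{1.4 Lemma.} \textit{Let $\Omega$ be a field with a valuation $\nu\colon\Omega^\times\to\R$ of residue characteristic different from $2$. Let $z_1,\dots,z_4\in\Omega^\times$ have linearly independent values in $\nu(\Omega^\times)/2\nu(\Omega^\times)$. Put $Q=(z_1,z_2)$ and $D=Q\otimes(z_3,z_4)$, and let $\theta^2=z_3$. Then $D$ is a division algebra. Moreover, let $g,g'\in (Q\otimes\Omega(\theta))^\times$ satisfy}
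\[
\Nrd g=\mu/\sigma\mu,\qquad \mu=(c_0+c_1\theta)\cdot\Nrd g',
\]
\textit{where $c_0,c_1\in\Omega$ and $\nu(c_0)>\nu(c_1)+\frac12\nu(z_3)$. Then $g\notin[D^\times,D^\times]$.}

\pf Let $e_1$, $e_2$, $e_3=\theta$, $e_4$ be the standard generators of $D$, so that $e_i^2=z_i$ and $e_ie_j=\pm e_je_i$. Their ordered products $e_J$, for $J\subset\{1,2,3,4\}$, form a basis of $D$. The monomials $ce_J$ with $c\in\Omega^\times$ form a group $\mathcal M$ with commutator subgroup $\{\pm1\}$. The formula
\[
\nu(ce_J)=\nu(c)+\tfrac12\textstyle\sum_{i\in J}\nu(z_i)
\]
defines a homomorphism $\mathcal M\to\R$. Monomials with different $J$ have different values. So every nonzero $y\in D$ has a unique term of least value. Let $\mathrm{in}(y)$ be the class of that term in $\mathcal M/(1+\mathfrak m)$, where $\mathfrak m$ is the maximal ideal of the valuation ring of $\Omega$.

When we expand a product $yy'$, the product of the two least terms has smaller value than every other product of terms. Hence $yy'\ne0$ and $\mathrm{in}(yy')=\mathrm{in}(y)\,\mathrm{in}(y')$. Thus $D$ is a division algebra, and $\mathrm{in}(y)=\pm1$ for $y\in[D^\times,D^\times]$.

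For nonzero $y\in Q\otimes\Omega(\theta)$ we have $\Nrd y=yy^*$, where the conjugation $*$ changes the signs of the terms involving $e_1$ or $e_2$. This has two consequences. First, $\mathrm{in}(\Nrd y)=\pm\,\mathrm{in}(y)^2$ is represented by an element of $\Omega^\times$. Second, if $\mathrm{in}(y)=\pm1$, then $\mathrm{in}(\Nrd y)=1$.

By the first consequence and the hypothesis on $c_0$ and $c_1$, the least term of $\mu$ lies in $\Omega^\times\theta$. Therefore $\mathrm{in}(\Nrd g)=\mathrm{in}(\mu/\sigma\mu)=-1$. Since $-1\notin1+\mathfrak m$, the second consequence shows that $\mathrm{in}(g)\ne\pm1$. \qed

\section*{2 \quad Reduced norms on an elliptic curve}

\no{2.1} \textit{The elliptic curve.} \quad Fix three distinct primes $\ell$, $p$, $r$, with $p$ and $r$ odd. The prime $p$ will supply Frobenius elements, and $r$ will supply the valuation for Lemma 1.4. The prime $\ell$ is needed only to treat $\ell$-adic ground fields. Put $a=p$ and $b=r\ell^5$, and consider the elliptic curve
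\[
E\colon\quad y^2=x(x-a)(x-b)
\]
over $\Q$, with origin $O$ and points $A=(a,0)$ and $B=(b,0)$ of order $2$. We have
\begin{equation}\tag{2.1.1}
j(E)=\frac{256\,(a^2-ab+b^2)^3}{a^2b^2(a-b)^2}.
\end{equation}
This number is integral neither at $p$ nor at $\ell$. In particular, $E$ has no complex multiplication.

We write $\tau_U$ for the translation by a point $U$, and put $\sigma=\tau_A^*$. Set
\[
\theta=\frac{y}{x-a},\qquad z=\theta^2,\qquad \omega=\frac{2x-b-z}{\theta}.
\]
The line through $A$ with slope $\theta$ meets $E$ in two more points, whose abscissas are the roots of $X^2-(b+z)X+az$. By the chord law, $\sigma$ exchanges these roots and changes the sign of $\theta$. Hence $\Q(E)=\Q(\theta,\omega)$, and
\begin{equation}\tag{2.1.2}
\sigma\theta=-\theta,\qquad \sigma\omega=\omega,\qquad
\omega^2=\frac{(b+z)^2}{z}-4a,\qquad
x-b=\frac{z-b}{2}+\frac{\omega}{2}\,\theta .
\end{equation}

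\no{2.2} \textit{The quartics and the quaternion algebra.} \quad Consider the polynomial
\[
P(X,s)=p^3X(s^2+X)^2+r\,(X^2-s)\bigl(X^2-p^2(s-1)\bigr).
\]
It has degree $4$ in $X$. Let $\Delta(s)$ be its discriminant. For $s\in\Qb$ with $\Delta(s)\ne0$, let $C_s$ be the smooth projective curve of genus one with affine equation $Y^2=P(X,s)$.

Let $\xi$ and $\eta$ be indeterminates. Define a ternary quadratic form over $\Q(\xi,\eta)$ by
\[
\varphi(v_0,v_1,v_2)=p^3\xi(v_2+\xi v_0)^2+\eta\,(v_1^2-v_0v_2)
+r\,(\xi^2v_0-v_1)\bigl(\xi^2v_0-p^2(v_1-v_0)\bigr).
\]
It is chosen so that
\begin{equation}\tag{2.2.1}
\varphi(1,s,s^2)=P(\xi,s).
\end{equation}
The determinant of $\varphi$ has degree $3$ in $\eta$, so it is not a square in $\Qb(\xi,\eta)$. Let $\delta$ be a square root of it. Let $Q$ be the even Clifford algebra of $\varphi$; it is a quaternion algebra over $\Q(\xi,\eta)$.

For a subfield $k_1\subset\Qb$ we put
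\[
F_{k_1}=k_1(\xi,\eta,\delta),\qquad L_{k_1}=F_{k_1}(E),\qquad K_{k_1}=F_{k_1}(z,\omega).
\]
Then $L_{k_1}=K_{k_1}(\theta)$ is a quadratic extension of $K_{k_1}$ with automorphism $\sigma$. Let $\cN_{k_1}\subset L_{k_1}^\times$ be the group of nonzero reduced norms of $Q\otimes L_{k_1}$. The group $\Gal(\Qb/\Q)$ acts on $L_{\Qb}$ through the coefficients, fixing $\xi,\eta,\delta,\theta,\omega$.

In 2.3--2.6 we assume that $k_1$ contains $\sqrt{-1}$ and the coordinates of the points of $E[4]$, and we omit the subscript $k_1$.

\no{2.3 Lemma.} \textit{Let $s\in k_1$. Every extension of $F$ in which $P(\xi,s)$ is a square splits $Q$.}

\pf Both $\det\varphi$ and $-1$ are squares in $F$. Hence $\varphi_F\simeq\langle\alpha,\beta,-\alpha\beta\rangle$ for some $\alpha,\beta\in F^\times$, and $Q_F\simeq(\alpha,\beta)$. So $\varphi_F$ is isometric to the form $v\mapsto v^2$ on the pure quaternions. By (2.2.1) there is a nonzero pure quaternion $v$ with $v^2=P(\xi,s)$. If $P(\xi,s)=c^2$ in an extension of $F$, then $v-c$ is a zero divisor. \qed

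\no{2.4 Definition.} A function $\lambda\in L^\times$ is \textit{admissible} if $Q$ is split by the residue field of every closed point of the curve $E_F$ at which $\lambda$ has odd order.

\no{2.5 Lemma.} \textit{If $\lambda$ is admissible and $U\in 2E(k_1)$, then $\tau_U^*\lambda\in\lambda\cN$.}

\pf Write $U=2U'$ with $U'\in E(k_1)$. Let $\pi\in E(L)$ be the generic point. On $E_L$, the divisor $(\pi)+(\pi+U)-2(\pi+U')$ has degree $0$ and sum $O$, so it is the divisor of a function $h$. Regard $\lambda$ as a function on $E_L$ by base change from $F$. Its zeros and poles are algebraic over $F$, so they are disjoint from those of $h$. Weil reciprocity gives
\[
\frac{\lambda\cdot\tau_U^*\lambda}{(\tau_{U'}^*\lambda)^2}
=\lambda(\operatorname{div}h)=h(\operatorname{div}\lambda)
=\prod_{v}N_{L(v)/L}\bigl(h(v)\bigr)^{\operatorname{ord}_v\lambda},
\]
where $v$ runs over the closed points of $E_L$ in the support of $\operatorname{div}\lambda$. If $\operatorname{ord}_v\lambda$ is odd, then $L(v)$ splits $Q$. By 1.1(c), every factor on the right lies in $\cN$, and so does every nonzero square. \qed

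\no{2.6} \textit{Marked coverings.} \quad A \textit{marked covering} is a pair $(s,\psi)$, where $s\in\Qb$ satisfies $\Delta(s)\ne0$, and $\psi\colon E\to C_s$ is a $\Qb$-morphism of odd degree such that $\psi(O)=(e,0)$ for a root $e$ of $P(X,s)$. If we take $(e,0)$ as the origin of $C_s$, then $\psi$ is an isogeny. We put
\[
f=X\circ\psi\in\Qb(E),\qquad \lambda_\psi=\frac{f-\xi}{f-e}.
\]

Suppose that $s$ and $\psi$ are defined over $k_1$. Then $\lambda_\psi\in L^\times$ is admissible. Indeed, its poles are the zeros of $f-e$, and these have even order because $X-e$ has a double zero on $C_s$. At a zero of $\lambda_\psi$ we have $f=\xi$. The residue field there contains the value of $Y\circ\psi$, which is a square root of $P(\xi,s)$, and Lemma 2.3 applies.

By Lemma 2.5 with $U=A$, we have $\lambda_\psi/\sigma\lambda_\psi\in\cN$. So we can choose a point
\begin{equation}\tag{2.6.1}
g_\psi\in G_{Q,z}(K_{k_1})\qquad\text{with}\qquad \Nrd g_\psi=\lambda_\psi/\sigma\lambda_\psi .
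\end{equation}

\no{2.7 Lemma.} \textit{Let $(s,\psi)$ be a marked covering. Let $\gamma\in\Gal(\Qb/\Q)$ satisfy}
\begin{equation}\tag{2.7.1}
\gamma s=s,\qquad \gamma\bigl(\psi(O)\bigr)=\psi(B).
\end{equation}
\textit{Then $\gamma\lambda_\psi/\lambda_\psi\in(x-b)\,\cN_{\Qb}$.}

\pf Write $\psi(O)=(e,0)$ and $e'=\gamma e$. The morphisms $\gamma\psi$ and $\psi\circ\tau_B$ from $E$ to $C_s$ have the same degree, and both send $O$ to $(e',0)$. Take this point as the origin of $C_s$. Since $E$ has no complex multiplication, $\mathrm{Hom}(E,C_s)$ is infinite cyclic, so the two isogenies agree up to sign. The function $X$ is even. Therefore $\gamma f=\tau_B^*f$, and
\[
\gamma\lambda_\psi=\tau_B^*(\lambda_\psi h),\qquad\text{where}\quad h=\frac{f-e}{f-e'}.
\]
Let $\Sigma=\psi^{-1}(e,0)$, a subgroup of $E$ of odd order. Then
\[
\operatorname{div}h=2\sum_{U\in\Sigma}\bigl((U)-(U+B)\bigr).
\]
As $\Sigma$ has odd order, the sum on the right is linearly equivalent to $(B)-(O)$. Since $\operatorname{div}(x-b)=2(B)-2(O)$, the function $h/(x-b)$ is a square in $\Qb(E)$. The function $\lambda_\psi h$ is admissible, because $h$ has even order everywhere. Now apply Lemma 2.5 over $\Qb$ with $U=B$. \qed

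\section*{3 \quad Tate curves and Frobenius elements}

Fix an embedding $\Qb\hookrightarrow\Qb_\ell$, and let $\hh=\Qb\cap\Q_\ell$ be the field of algebraic $\ell$-adic numbers. The aim of this section is the following result.

\no{3.1 Proposition.} \textit{There is a finite extension $k_1\subset\Qb$ of $\hh$, containing $\sqrt{-1}$ and the coordinates of $E[4]$, with the following property. For every number field $k'\subset\Qb$ there exist a marked covering $(s,\psi)$ defined over $k_1$ and an element $\gamma\in\Gal(\Qb/k')$ that satisfy $(2.7.1)$.}

\medskip
The proof is given in 3.4 and 3.5, after two preliminaries.

\no{3.2 Lemma.} \textit{Let $\F$ be a finite field of odd characteristic, let $\kappa\in\F^\times$, and let $N_0\ge1$. There exist a finite extension $\F'$ of $\F$ and an element $\zeta\in\F'^\times$ of order prime to $N_0$ such that $1-\kappa\zeta$ is not a square in $\F'$.}

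\pf Let $c=\#\F$, and let $\F'/\F$ have prime degree $m>N_0$. The number $(c^m-1)/(c-1)$ is prime to $N_0$. Indeed, let $p_0$ be a prime dividing it. The order of $c$ modulo $p_0$ is $1$ or $m$. In the first case $p_0=m$, and in the second case $m$ divides $p_0-1$. In both cases $p_0>N_0$. Therefore $w^{c-1}$ has order prime to $N_0$ for every $w\in\F'^\times$.

Let $\chi$ be the quadratic character of $\F'$. The polynomial $1-\kappa w^{c-1}$ has $c-1$ simple roots, so Weil's bound ([LN], Theorem 5.41) gives
\[
\Bigl|\sum_{w\in\F'}\chi(1-\kappa w^{c-1})\Bigr|\le(c-2)\,c^{m/2}.
\]
If no term were equal to $-1$, the sum would be at least $c^m-(c-1)$. This is impossible for large $m$. A term equal to $-1$ has $w\ne0$, and we take $\zeta=w^{c-1}$. \qed

\no{3.3} \textit{Tate curves} ([Si], Ch.~V). \quad An elliptic curve over $\Qb_p$ with non-integral $j$-invariant is isomorphic to $\Gm/q^{\Z}$, where $q$ has positive valuation and $1/j=q-744q^2+\cdots\in\Z[[q]]$. We call the class of $-1$ the \textit{toric point} of order $2$.

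Let $X$ be an even function of degree $2$ on the curve. Let $X_0$ be its value at the origin, and let $X_1,X_2,X_3$ be its values at the three points of order $2$. Then the first of these points is toric if and only if the cross-ratio
\begin{equation}\tag{3.3.1}
\frac{(X_0-X_1)(X_2-X_3)}{(X_0-X_2)(X_1-X_3)}
\end{equation}
has positive valuation. Indeed, the cross-ratio does not depend on $X$, so we may use the standard coordinate of the Tate curve. That coordinate has a pole at the origin, is congruent to $-1/4$ at the class of $-1$, and has positive valuation at the classes of $\pm\sqrt q$.

Taking $(X_0,X_1,X_2,X_3)=(\infty,b,0,a)$, we see that the toric point of $E$ over $\Qb_p$ is $B$. By (2.1.1), the parameter $q\in\Q_p$ of $E$ satisfies
\begin{equation}\tag{3.3.2}
q\equiv p^2/(256\,b^2)\pmod{p^3}.
\end{equation}

\no{3.4} \textit{Construction of the covering.} \quad By Serre's theorem [Se], the image of $\Gal(\Qb/\Q)$ in $\Aut(E_{\mathrm{tors}})=\GL_2(\widehat\Z)$ is open. So there is an even integer $N_0$ such that $\Gal(\Qb/\Q)$ maps onto $\Aut(E[N])$ for all $N$ prime to $N_0$.

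Let $k'$ be a number field. We may assume that it is Galois over $\Q$. Fix an embedding $\Qb\hookrightarrow\Qb_p$, and let $\F$ be the residue field of $k'\Q_p$. Apply Lemma 3.2 with $\kappa=1/(16b^2)$, which is a square in $\F_p^\times$. We obtain $\F'$ and $\zeta$. Lift $\zeta$ to a root of unity of the same order $n$, again denoted by $\zeta$, in the unramified extension $W$ of $\Q_p$ with residue field $\F'$.

The $j$-invariant of a curve $Y^2=a_4X^4+\dots+a_0$ of genus one is $256I^3/\Delta$, where $\Delta$ is the discriminant of the quartic and $I=12a_4a_0-3a_3a_1+a_2^2$. The discriminant of $(X^2-\alpha)(X^2-\beta)$ is $16\alpha\beta(\alpha-\beta)^4$. Hence for the quartic $P(X,s)$ we have, in $\Z[s]$,
\begin{equation}\tag{3.4.1}
I(s)\equiv r^2s^2\pmod p,\qquad \Delta(s)\equiv16\,r^6p^2s^5(s-1)\pmod{p^3}.
\end{equation}
In particular, the rational function $j(C_s)=256I(s)^3/\Delta(s)$ is not constant.

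Let $j'\in W$ be the $j$-invariant of $\Gm/(q\zeta)^{\Z}$. By (3.3.2), the element $1/(p^2j')$ is a unit congruent to $\zeta/(256b^2)$ modulo $p$. Consider the equation
\[
\Delta(s)/p^2=256\,I(s)^3/(p^2j').
\]
By (3.4.1) its reduction modulo $p$ is, up to a nonzero factor,
\[
s^5\bigl((1-\kappa\zeta)s-1\bigr)=0 .
\]
By Hensel's lemma it has a solution $s\in W$ with reduction $\bar s=(1-\kappa\zeta)^{-1}$. Then $I(s)$ is a unit, $\Delta(s)\ne0$, and $j(C_s)=j'$. The element $\bar s$ is not a square in $\F'$. Neither is $\bar s-1=\kappa\zeta\bar s$, because $\kappa$ is a square and $\zeta$ has odd order.

Modulo $p$ we have
\[
P(X,s)\equiv rX^2(X^2-\bar s),\qquad p^{-2}P(pX,s)\equiv-r\bar s\,\bigl(X^2-(\bar s-1)\bigr).
\]
So $P(X,s)$ has two unit roots $e_1,e_2$ with reductions $\pm\sqrt{\bar s}$, and two roots $e_3,e_4$ of positive valuation. Take $(e_1,0)$ as the origin of $C_s$. By the criterion (3.3.1), the toric point of $C_s$ is $(e_2,0)$.

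Since $q^n=(q\zeta)^n$, the map $u\mapsto u^n$ induces an isogeny over $\Qb_p$
\[
\psi\colon\ E\simeq\Gm/q^{\Z}\longrightarrow\Gm/(q\zeta)^{\Z}\simeq C_s .
\]
Its kernel has order $n^2$. The kernel is cyclic, because an $n$-th root of $q\zeta$ has order $n^2$ modulo $q^{\Z}$. As $n$ is odd, $\psi$ sends the toric point to the toric point. Thus
\[
\psi(O)=(e_1,0),\qquad\psi(B)=(e_2,0).
\]
The number $j(C_s)=j(E/\ker\psi)$ is algebraic, and $j(C_s)$ is a nonconstant rational function of $s$ over $\Q$. Hence $s\in\Qb$, and the isogeny $\psi$ is defined over $\Qb$. So $(s,\psi)$ is a marked covering.

The field $k'W$ is unramified over $k'\Q_p$ and has residue field $\F'$. Choose an element of $\Gal(\Qb_p/k'W)$ that induces the Frobenius automorphism of $\overline{\F}_p/\F'$, and let $\gamma\in\Gal(\Qb/k')$ be its restriction. It fixes $s$. It exchanges $e_1$ and $e_2$, because $\bar s$ is not a square in $\F'$. This proves (2.7.1).

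\no{3.5} \textit{The field of definition.} \quad The field $\hh$ has the same absolute Galois group as $\Q_\ell$, so it has finitely many extensions of each degree. Let $k_1$ be the compositum of those of degree at most $192$. It contains $\sqrt{-1}$. It also contains the coordinates of $E[4]$, since $\GL_2(\Z/4)$ has order $96$.

The curve $E$, the point $B$ and the polynomial $P$ are defined over $\Q$, and $k'/\Q$ is Galois. So for any $\alpha\in\Gal(\Qb/\Q)$ we may replace $(s,\psi,\gamma)$ by $(\alpha s,\alpha\psi,\alpha\gamma\alpha^{-1})$ without affecting (2.7.1).

Over $\Q_\ell$, the curve $E$ is a quadratic twist of a Tate curve. The roots of unity of order dividing $n^2$ therefore give a cyclic subgroup $\Sigma\subset E(\Qb)$ of order $n^2$ that is defined over $\hh$. Since $n$ is prime to $N_0$, the group $\Gal(\Qb/\Q)$ permutes the cyclic subgroups of order $n^2$ transitively. We may thus assume that $\ker\psi=\Sigma$.

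Now $j(C_s)=j(E/\Sigma)$ lies in $\hh$. The polynomials $I^3$ and $\Delta$ have degree at most $24$ in $s$, so $[\hh(s):\hh]\le24$. The point $\psi(O)=(e,0)$ is defined over an extension of $\hh(s)$ of degree at most $4$. Over $\hh(s,e)$, the curves $E/\Sigma$ and $C_s$ are elliptic curves with geometric automorphism group $\{\pm1\}$. The isomorphism between them induced by $\psi$ is therefore defined over a further extension of degree at most $2$. Altogether, $(s,\psi)$ is defined over an extension of $\hh$ of degree at most $192$, hence over $k_1$. Proposition 3.1 is proved. \qed

\section*{4 \quad Infinite groups of $R$-equivalence classes}

\no{4.1} \textit{The ground field.} \quad Let $k$ be a field of characteristic $0$ with the following property.

\smallskip
\noindent(4.1.1) \quad \textit{For some prime $\ell$, a finite extension of $k$ contains the field $\hh$ of algebraic $\ell$-adic numbers.}
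\smallskip

\noindent Algebraically closed fields, real closed fields and $\ell$-adic fields have this property. We use this prime $\ell$ in Sections 2 and 3. We fix an algebraic closure $\bar k\supset\Qb$ of $k$, and take $k_1$ as in Proposition 3.1.

Let $K/k$ be a finitely generated extension of transcendence degree $d\ge3$. By 1.1(a), we are free to replace $k$ and $K$ by finite extensions. So we assume that $k\supset k_1$, and that $K=k(z_1,\dots,z_d,w)$ is the function field of an absolutely irreducible hypersurface $\Phi(z_1,\dots,z_d,w)=0$, where $z_1,\dots,z_d$ is a transcendence basis. After another finite extension of $k$ and a translation, we may also assume that $\Phi(0)=0$ and $(\partial\Phi/\partial w)(0)=1$.

Extend the $r$-adic valuation of $\Q$ to a valuation $\nu$ of $\bar k$ with value group $\Q$ and $\nu(r)=1$. (Take the Gauss extension on a transcendence basis, and then any extension to $\bar k$.) We rescale the coordinates, replacing $\Phi$ by $r^{-m}\Phi(r^{2m}z_1,\dots,r^{2m}z_d,r^mw)$ for a large $m$. Then all coefficients of $\Phi-w$ have positive valuation.

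If $d=3$, let $z_4$ be a new indeterminate. Put $d'=\max(d,4)$. Choose positive real numbers $\epsilon_1,\dots,\epsilon_{d'}$ such that $1,\epsilon_1,\dots,\epsilon_{d'}$ are linearly independent over $\Q$ and
\begin{equation}\tag{4.1.2}
2\epsilon_1<\epsilon_2,\qquad \epsilon_1+\epsilon_2<1,\qquad \epsilon_3<1.
\end{equation}
Extend $\nu$ to the monomial valuation of $\bar k(z_1,\dots,z_{d'})$ with $\nu(z_i)=\epsilon_i$, and let $\Omega$ be the completion. Its value group is $\Q\oplus\Z\epsilon_1\oplus\dots\oplus\Z\epsilon_{d'}$, and its residue characteristic is $r$. From now on we make the identifications
\[
\xi=z_1,\qquad\eta=z_2,\qquad z=z_3,\qquad t=z_4 .
\]

\no{4.2 Lemma.} \textit{The fields $K\otimes_k\bar k$ and $K_{\Qb}$ embed into $\Omega$, compatibly with these identifications. Moreover, $\nu(\omega)=0$ and $Q_\Omega\simeq(z_1,z_2)$.}

\pf By Hensel's lemma, $\Phi$ has a root $w$ in $\Omega$. This gives the first embedding.

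Let $\mathfrak m$ be the maximal ideal of the valuation ring of $\Omega$. Every element of $\bar k^\times(1+\mathfrak m)$ is a square in $\Omega$. Since $\nu(b)=1>\epsilon_3$, the element $(b+z)^2/z$ has value $\epsilon_3>0$, while $4a$ is a unit. By (2.1.2), $\omega^2$ is the square of a unit of $\Omega$.

In the variables $v_0$, $v_1$ and $v_2'=v_2+\xi v_0$ we have
\[
\varphi=\xi\eta\,v_0^2+\eta\,v_1^2+p^3\xi\,v_2'^{\,2}-\eta\,v_0v_2'+r\,\varphi_1(v_0,v_1),
\]
where $\varphi_1$ has coefficients in $\Z[\xi]$. Let $(m_{ij})$ be the Gram matrix. By (4.1.2), its diagonal entries are $\xi\eta$, $\eta$ and $p^3\xi$, up to factors in $1+\mathfrak m$. Off the diagonal we have $\nu(m_{01})\ge1$, $\nu(m_{02})=\epsilon_2$ and $m_{12}=0$. So (4.1.2) gives
\[
2\nu(m_{ij})>\nu(m_{ii})+\nu(m_{jj})\qquad(i\ne j).
\]
Each principal minor is therefore the product of its diagonal entries, up to a factor in $1+\mathfrak m$. It follows that $\varphi_\Omega\simeq\langle\xi\eta,\eta,\xi\rangle$. Hence $\det\varphi$ is a square in $\Omega$, and $Q_\Omega\simeq(\xi,\eta)$.

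We have shown that $\delta^2$ and $\omega^2$ are squares in $\Omega$. So $K_{\Qb}=\Qb(\xi,\eta,z)(\delta,\omega)$ embeds into $\Omega$. \qed

\medskip
We fix these embeddings and put $K'=K(\delta,\omega)\subset\Omega$. This is a finite extension of $K$ that contains $K_{k_1}$. Let $D$ be the algebra $Q\otimes(z,t)$ over $K'(t)$; note that $K'(t)=K'$ if $d\ge4$. By Lemmas 4.2 and 1.4, $D_\Omega$ is a division algebra, and hence so is $D$.

\no{4.3 Proposition.} \textit{As $(s,\psi)$ runs over the marked coverings defined over $k_1$, the points $g_\psi\in G_{Q,z}(K')$ of $(2.6.1)$ have infinitely many distinct images in $\SK_1(D)$.}

\pf Let $M\subset\Omega$ be the compositum of $K'(t)$ and $\bar k$. It suffices to show that the $g_\psi$ have infinitely many images in $\SK_1(D_M)$. Suppose that they have finitely many, and choose a finite set of representatives.

The field $M$ is finitely generated over $\bar k$. So there exist a subfield $k_0\subset\bar k$, finitely generated over $\Q$, and a regular extension $M_0\subset M$ of $k_0$, such that $M$ is the field of fractions of $\bar k\otimes_{k_0}M_0$. Enlarging $k_0$, we may assume that $M_0$ contains $\xi,\eta,z,t,\delta,\omega$ and that the chosen representatives are defined over $M_0$.

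The group $\Aut(\bar k/k_0)$ acts on $M$ over $M_0$, and hence on $D_M$ and on $\SK_1(D_M)$. It fixes the class of every $g_\psi$. Its action preserves $Q\otimes M(\theta)$ and commutes with $\Nrd$ and $\sigma$. On the subfield $L_{\Qb}$ of $M(\theta)$ it acts through the coefficients, as in 2.2.

The field $k'=k_0\cap\Qb$ is a number field. Choose $(s,\psi)$ and $\gamma\in\Gal(\Qb/k')$ as in Proposition 3.1. Since $k_0$ and $\Qb$ are linearly disjoint over $k'$, we can extend $\gamma$ to an element of $\Aut(\bar k/k_0)$. Then
\[
g=\gamma(g_\psi)\,g_\psi^{-1}\in[D_M^\times,D_M^\times]\subset[D_\Omega^\times,D_\Omega^\times].
\]

On the other hand, $\Nrd g=\mu/\sigma\mu$ with $\mu=\gamma\lambda_\psi/\lambda_\psi$. By Lemma 2.7, $\mu$ is the product of $x-b$ and a reduced norm from $Q\otimes\Omega(\theta)$. By (2.1.2) we have $x-b=c_0+c_1\theta$, where $c_0=(z-b)/2$ and $c_1=\omega/2$. These satisfy
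\[
\nu(c_0)=\epsilon_3>\tfrac12\epsilon_3=\nu(c_1)+\tfrac12\nu(z).
\]
Lemma 1.4 now gives $g\notin[D_\Omega^\times,D_\Omega^\times]$, a contradiction. \qed

\no{4.4 Theorem.} \textit{Let $k$ be a field of characteristic $0$ that satisfies $(4.1.1)$. Let $K$ be a finitely generated extension of $k$ of transcendence degree $d$.}
\begin{enumerate}
\item[(i)] \textit{If $d\ge3$, there is a connected semisimple $K$-group $G$ such that $G(K)/R$ is infinite.}
\item[(ii)] \textit{If $d\ge4$, there is a biquaternion division algebra $D$ over a finite extension $K'$ of $K$ such that $\SK_1(D)$ is infinite. The simply connected $K$-group $R_{K'/K}\SL_1(D)$ has infinitely many $R$-equivalence classes.}
\end{enumerate}

\pf By Proposition 4.3 and (1.2.1), the group $G_{Q,z}(K')/R$ is infinite. Lemma 1.3 gives a connected semisimple $K'$-group $G'$ with $G'(K')/R$ infinite. By 1.1(a), the group $G=R_{K'/K}G'$ satisfies (i).

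If $d\ge4$, the algebra $D$ of Proposition 4.3 has center $K'$. So (ii) follows from that proposition, 1.1(a) and 1.1(b). \qed

\no{4.5 Example.} Take $\ell=2$, $p=3$ and $r=5$, so that
\[
\varphi=27\xi(v_2+\xi v_0)^2+\eta\,(v_1^2-v_0v_2)+5\,(\xi^2v_0-v_1)(\xi^2v_0+9v_0-9v_1).
\]
Let $Q$ be the even Clifford algebra of $\varphi$. For $k=\Qb$ or $k=\C$, put
\[
K'=k(\xi,\eta,z)\Bigl(\sqrt{\det\varphi},\ \sqrt{(z+160)^2/z-12}\,\Bigr).
\]
Proposition 4.3, applied to $K=k(\xi,\eta,z)$ and $\Phi=w$, shows that the algebra $Q\otimes(z,t)$ over $K'(t)$ has infinite $\SK_1$, and that $G_{Q,z}(K')/R$ is infinite.

The group $G_{Q,z}$ has the same algebraic fundamental group as the rational torus $T$ of 1.2, for which $T(K')/R$ is trivial. So over the function field of a complex threefold, the map on $R$-equivalence classes induced by $\mathrm{ab}^0$ can have infinite kernel.

The algebra $Q\otimes(z,t)$ is defined over $\Q(\xi,\eta,z,\delta,\omega,t)$. Any finite set of classes over $\Qb$ is defined over some number field $k'$. Hence the orders of the groups $\SK_1$ of this algebra over the fields $k'(\xi,\eta,z,\delta,\omega,t)$ have no finite bound.

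\no{4.6 Corollary.} \textit{Let $K$ be finitely generated over an algebraically closed field of characteristic $0$, with transcendence degree $d$. Then $G(K)/R$ is finite for all connected reductive $K$-groups $G$ if and only if $d\le2$.}

\pf The necessity is Theorem 4.4(i). The sufficiency is known. For $d=2$ and groups without factors of type $E_8$, it is proved in [CTGP]. The factors of type $E_8$ are direct factors. They are Weil restrictions of split groups by [dJHS], and hence rational. The case $d<2$ follows, because $G(K)/R$ is unchanged by purely transcendental extensions (see [CT2], \S7). \qed

\no{4.7 Corollary.} \textit{Let $K$ be as in Theorem $4.4$, with $d\ge4$. There is an isotropic, simply connected, almost $K$-simple group $G$ whose Whitehead group $G(K)/G(K)^+$ is infinite. Here $G(K)^+$ is the subgroup generated by the unipotent elements.}

\pf Take $G=R_{K'/K}\SL_2(D)$, with $D$ as in Theorem 4.4(ii). The Dieudonn\'e determinant identifies $G(K)/G(K)^+$ with $\SK_1(D)$; see [Gi2]. \qed

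\no{4.8 Corollary.} \textit{Let $K$ and $G$ be as in Theorem $4.4\mathrm{(i)}$, and let $u$ be an indeterminate. Then the defect of weak approximation for $G$ over $K(u)$ at $u=0$ and $u=1$ is infinite. That is, the closure of $G(K(u))$ has infinite index in $G(K(\!(u)\!))\times G(K(\!(u-1)\!))$.}

\pf Let $g\in G(K)$, and suppose that $(1,g)$ lies in the closure. The pairs of integral points that reduce to $(1,g)$ form an open set. So some element of $G(K(u))$ is regular at $0$ and $1$, with values $1$ and $g$. Thus $g$ is $R$-trivial. It follows that the subgroup $1\times G(K)$ meets infinitely many cosets of the closure. \qed

\bigskip
\begin{center}\textbf{References}\end{center}

\begin{list}{}{\setlength{\leftmargin}{4.5em}\setlength{\labelwidth}{4em}\setlength{\labelsep}{0.5em}\setlength{\itemsep}{3pt}\setlength{\parsep}{0pt}}

\item[{[Bo1]}] Borovoi, M.: Non-abelian hypercohomology of a group with coefficients in a crossed module, and Galois cohomology. arXiv:2606.07768.

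\item[{[Bo2]}] Borovoi, M.: Abelian Galois cohomology of reductive groups. Mem. Amer. Math. Soc. \textbf{132}, no. 626 (1998).

\item[{[BK]}] Borovoi, M., Kunyavski\u{\i}, B.: Arithmetical birational invariants of linear algebraic groups over two-dimensional geometric fields (with an appendix by P. Gille). J. Algebra \textbf{276}, 292--339 (2004).

\item[{[CT1]}] Colliot-Th\'el\`ene, J.-L.: R\'esolutions flasques des groupes lin\'eaires connexes. J. reine angew. Math. \textbf{618}, 77--133 (2008).

\item[{[CT2]}] Colliot-Th\'el\`ene, J.-L.: Une liste de probl\`emes. arXiv:2212.05791.

\item[{[CTGP]}] Colliot-Th\'el\`ene, J.-L., Gille, P., Parimala, R.: Arithmetic of linear algebraic groups over two-dimensional geometric fields. Duke Math. J. \textbf{121}, 285--341 (2004).

\item[{[CTS]}] Colliot-Th\'el\`ene, J.-L., Sansuc, J.-J.: La $R$-\'equivalence sur les tores. Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10}, 175--229 (1977).

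\item[{[Di]}] Diaz, H. A.: The Chow group mod $\ell$ for a product of elliptic curves. arXiv:1707.00220.

\item[{[dJHS]}] de Jong, A. J., He, X., Starr, J. M.: Families of rationally simply connected varieties over surfaces and torsors for semisimple groups. Publ. Math. IH\'ES \textbf{114}, 1--85 (2011).

\item[{[Ga]}] Gabber, O.: Appendix to J.-L. Colliot-Th\'el\`ene, Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees. Enseign. Math. \textbf{48}, 127--146 (2002).

\item[{[Gi1]}] Gille, P.: La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global. Publ. Math. IH\'ES \textbf{86}, 199--235 (1997).

\item[{[Gi2]}] Gille, P.: Le probl\`eme de Kneser--Tits. S\'eminaire Bourbaki, exp. 983. Ast\'erisque \textbf{326}, 39--81 (2009).

\item[{[GS]}] Gille, P., Szamuely, T.: Central Simple Algebras and Galois Cohomology. Cambridge: Cambridge University Press 2006.

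\item[{[LN]}] Lidl, R., Niederreiter, H.: Finite Fields, 2nd ed. Cambridge: Cambridge University Press 1997.

\item[{[Me]}] Merkurjev, A. S.: $K$-theory of simple algebras and algebraic groups. In: Proc. Symp. Pure Math. vol. 58, Part 1, pp. 65--83. Providence: AMS 1995.

\item[{[No]}] Nori, M. V.: Cycles on the generic abelian threefold. Proc. Indian Acad. Sci. Math. Sci. \textbf{99}, 191--196 (1989).

\item[{[Pl1]}] Platonov, V. P.: The Tannaka--Artin problem and reduced $K$-theory. Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40}, 227--261 (1976).

\item[{[Pl2]}] Platonov, V. P.: The infinitude of the reduced Whitehead group in the Tannaka--Artin problem. Mat. Sb. \textbf{100}, 191--200 (1976).

\item[{[Sca]}] Scavia, F.: Varieties over $\Qb$ with infinite Chow groups modulo almost all primes. arXiv:2307.05729.

\item[{[Sch]}] Schoen, C.: Complex varieties for which the Chow group mod $n$ is not finite. J. Algebraic Geom. \textbf{11}, 41--100 (2002).

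\item[{[Se]}] Serre, J.-P.: Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. Invent. Math. \textbf{15}, 259--331 (1972).

\item[{[Si]}] Silverman, J. H.: Advanced Topics in the Arithmetic of Elliptic Curves. New York: Springer 1994.

\item[{[Th]}] Nguyen Quoc Thang: Weak approximation, Brauer and $R$-equivalence in algebraic groups over arithmetical fields. J. Math. Kyoto Univ. \textbf{40}, 247--291 (2000). Numbering as in arXiv:alg-geom/9711015.

\item[{[To]}] Totaro, B.: Complex varieties with infinite Chow groups modulo 2. Ann. of Math. \textbf{183}, 363--375 (2016).

\item[{[Vo]}] Voskresenski\u{\i}, V. E.: Algebraic Groups and Their Birational Invariants. Providence: AMS 1998.

\end{list}

\end{document}
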